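# The sharp inner radius of nodal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how thin a nodal domain of a Laplace eigenfunction can be in dimension $d\ge3$. On round spheres and square tori we construct nodal domains of inner radius $O(\lambda^{-1/2}(\log\log\lambda)^{-1/2})$ for $d=3$ and $O(\lambda^{-1/2}(\log\lambda)^{-(d-3)/2})$ for $d\ge4$. These match the best known lower bounds. In dimension three we prove a lower bound with the optimal constant, valid on every closed manifold and attained asymptotically on the sphere. We also determine the smallest inner radius for a random spherical harmonic: it obeys the same law with one more logarithm.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $d$, and let $u\not\equiv0$ be a real solution of $\Delta u+\lambda u=0$ with $\lambda>0$. A *nodal domain* is a component $\Omega$ of $\{u\neq0\}$. Its *inner radius* is the radius of the largest geodesic ball it contains. Put
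$$\mathfrak r(u)=\sqrt\lambda\,\min_\Omega\operatorname{inrad}\Omega,\qquad \mathfrak r_M(\lambda)=\inf_u\mathfrak r(u),$$
where the infimum is over eigenfunctions with eigenvalue $\lambda$. For large $N$ put
$$\Phi_3(N)=(\log\log N)^{-1/2},\qquad \Phi_d(N)=(\log N)^{-(d-3)/2}\quad(d\ge4).$$

### Previous results

It is classical that $\mathfrak r(u)\le C_M$. The question of how small $\mathfrak r(u)$ can be goes back to Polterovich (see [CM]). Mangoubi [M1] proved $\mathfrak r(u)\ge c_M$ on surfaces.

For $d\ge3$, lower bounds by negative powers of $\lambda$ were proved in [M1, M2] and, for analytic metrics, in [G]. Charron and Mangoubi [CM] obtained $\mathfrak r(u)\ge c_M(\log\lambda)^{-(d-2)/2}$. The best known bound is due to Charron [Ch]:
$$\mathfrak r(u)\ge c_M\,\Phi_d(\lambda).\tag{1}$$
Charron also showed that $\mathfrak r(u)\to0$ along a sequence of toral eigenfunctions, with no rate, and asked for the optimal lower bound.

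### New results

Our first theorem answers this question: (1) is optimal in every dimension.

**Theorem 1.** *Let $d\ge3$. Then*
$$\mathfrak r_M(\lambda)\le C_d\,\Phi_d(\lambda)$$
*for every large eigenvalue $\lambda$ of the round sphere $M=S^d$, and for every large eigenvalue $\lambda\equiv1\pmod4$ of the torus $M=\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. Consequently $\mathfrak r_M(\lambda)\asymp\Phi_d(\lambda)$ in these cases.*

In dimension three we identify the constant. Let $\Lambda(s)$ be the infimum of the lengths $\mathcal H^1(S)$ of compact connected sets $S\subset\mathbb R^3$ whose closed $1$-neighbourhood contains $[0,s]^3$. Set
$$\theta=\lim_{s\to\infty}\frac{\Lambda(s)}{s^3},\qquad \kappa=\sqrt{2\pi\theta}.$$
Lemma 4 shows that the limit exists and that $\sqrt2\le\kappa\le(4\pi/\sqrt{27})^{1/2}<1.556$.

**Theorem 2.** *On every closed three-dimensional Riemannian manifold,*
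$$\mathfrak r_M(\lambda)\ge\frac{\kappa-o(1)}{\sqrt{\log\log\lambda}}\qquad(\lambda\to\infty).$$
*The constant is optimal: $\mathfrak r_M(\lambda)\sqrt{\log\log\lambda}\to\kappa$ on $S^3$, and also on $\mathbb T^3$ along $\lambda\equiv1\pmod 4$.*

Domains much thinner than the wavelength also occur for typical eigenfunctions.

**Theorem 3.** *Let $d\ge3$. Let $u$ be uniformly distributed on the $L^2$ unit sphere of the space of real spherical harmonics of degree $k$ on $S^d$, so that $\lambda=k(k+d-1)$. With probability tending to one as $k\to\infty$,*
$$c_d\,\Phi_d(\log\lambda)\le\mathfrak r(u)\le C_d\,\Phi_d(\log\lambda).$$
*If $d=3$, then $\mathfrak r(u)\sqrt{\log\log\log\lambda}\to\kappa$ in probability.*

We do not determine the numerical value of $\theta$, or optimal constants for $d\ge4$. Section 5 also yields (1), so no proof below depends on [Ch].

### Method and credit

We force the eigenfunction to be negative on a dense network of thin tubes. That thin tubes have little effect on the first eigenvalue is classical [RT]. The use of Runge approximation to prescribe nodal sets is due to Enciso, Peralta-Salas and Torres de Lizaur [EP, EPT]. These two ideas give the examples in [Ch].

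To get a rate we use the duality between approximation and propagation of smallness (compare [RS]). The frequency needed is exponential in the number of balls in a chain leading out of the network. In dimension three we take a network of nearly minimal length. For $d\ge4$ we take a hierarchy of grids, in which thin tubes lead quickly into thicker ones.

The lower bound uses the Domar-type growth argument of [CM] and the idea of [Ch] that chains of balls carry capacity. We work near a maximum point, as in [GM]. The new step is a blow-up whose limit is a network with length dominated by a measure of mean density at most one. The proof of Theorem 3 is in the spirit of the barrier method of [NS].

## 2. Preliminaries

From now on $d\ge3$. In coordinates, $B(x,r)$ is a Euclidean ball, $B_r=B(0,r)$, and $|E|$ is Lebesgue measure. The Newtonian kernel is $G(x)=\gamma_d|x|^{2-d}$, with $-\Delta G=\delta_0$ and $\gamma_3=1/(4\pi)$. A set is *$\varepsilon$-dense* if every point is at distance at most $\varepsilon$ from it. Convergence of measures means vague convergence.

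Besides standard elliptic theory we use the following results.

**(A) Propagation of smallness** [LM, Theorem 2.1]. There are $C_0\ge1$ and $\alpha\in(0,1)$, depending only on $d$, with the following property. Suppose that $\Delta_gv+\tau v=0$ in $B(x,2r)$, where $0\le\tau r^2\le1$ and $\|g-I\|_\infty+r\|\partial g\|_\infty\le\frac12$. If $E\subset B(x,r)$ and $|E|\ge2^{-d}|B(x,r)|$, then
$$\sup_{B(x,r)}|v|\le C_0\Big(\sup_E|v|\Big)^{\alpha}\Big(\sup_{B(x,2r)}|v|\Big)^{1-\alpha}.$$
This is the cited theorem applied, after scaling, to $e^{t\sqrt\tau}v(x)$. Its constants depend on the coefficients only through their ellipticity and Lipschitz bounds.

**(B) Growth.** By the Faber–Krahn inequality, every nodal domain has volume at least $c_M\lambda^{-d/2}$. The Remez inequality for eigenfunctions [LM, §1], which rests on [DF], states that
$$\sup_M|u|\le C\,(C\operatorname{vol}M/\operatorname{vol}E)^{C\sqrt\lambda}\sup_E|u|.$$
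Hence $\sup_M|u|\le e^{\lambda}\sup_\Omega|u|$ for every nodal domain, once $\lambda$ is large.

**(C) Lattice points.** There is $\gamma>0$ such that, for all large $\lambda\equiv1\pmod4$, the set
$$\mathcal D_\lambda=\{n/\sqrt\lambda:\ n\in\mathbb Z^d,\ |n|^2=\lambda\}$$
is $\lambda^{-\gamma}$-dense in $S^{d-1}$.

For $d=3$ this is the quantitative equidistribution theorem of Duke, Schulze-Pillot, Golubeva and Fomenko; see [DS] and [BRS, §1.4]. The case $d\ge4$ follows from it. Given $\xi\in S^{d-1}$, permute coordinates so that $|\xi_1|\ge d^{-1/2}$. Choose even integers $n_j=\sqrt\lambda\,\xi_j+O(1)$ for $j\ge4$, and apply the case $d=3$ to $\lambda-\sum_{j\ge4}n_j^2$.

**(D) Vitali's theorem** [F, Theorem 1.10]. Let $E$ be a Borel set. Let $\mathcal V$ be a family of closed sets such that each point of $E$ lies in members of arbitrarily small positive diameter. Then there are disjoint $P_i\in\mathcal V$ with either $\sum\operatorname{diam}P_i=\infty$ or $\mathcal H^1(E\setminus\bigcup P_i)=0$.

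The next lemma collects elementary facts about the covering problem defining $\theta$. See [CT] for background on that problem.

**Lemma 4.** *The limit $\theta$ exists, and $1/\pi\le\theta\le2/\sqrt{27}$. For every $\theta'>\theta$ there is a connected, $1$-dense, lattice-periodic, locally finite union of segments in $\mathbb R^3$ with length per unit volume less than $\theta'$.*

*Proof.* If $S$ is a competitor for $\Lambda(s)$, it can be joined to $S+se_1$, $S+se_2$ and $S+se_3$ by segments of length at most $2$. Taking translates gives $\Lambda(ns)\le n^3(\Lambda(s)+6)$. Since $\Lambda$ is monotone, the limit exists.

A continuum of finite length is arcwise connected [F, Lemma 3.12]. So a finite $\eta$-net in $S$ is spanned by a finite tree of arcs in $S$. Straightening the arcs gives a connected polygonal set, no longer than $S$, whose $(1+\eta)$-neighbourhood contains the cube. Periodize it as above and shrink by the factor $1+\eta$. For large $s$, small $\eta$ and nearly optimal $S$, this gives the last assertion.

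Adding one edge at a time shows that the $r$-neighbourhood of a connected polygonal set of length $\ell$ has volume at most $\pi r^2\ell+\frac43\pi r^3$. Hence $\theta\ge1/\pi$.

For the upper bound, tile the plane by regular hexagons of circumradius $1$ and area $\sqrt{27}/2$. Take the vertical lines through their centres, and connect them at a cost of $O(s^2)$. ∎

## 3. A thin nodal domain with controlled growth

In Sections 3 and 4, $N$ is a large integer, and $X$ is either $\mathbb R^d$ or a round sphere of radius at least $N$. We use normal coordinates, in which the metric is $dr^2+s(r)^2d\omega^2$. On bounded sets it converges smoothly to the Euclidean metric as $N\to\infty$. All estimates are uniform in $X$. A *solution* means a real solution of $\Delta_Xh+h=0$.

Call $a$ *admissible* if $d=3$ and $a>\kappa$, or if $d\ge4$ and $a\ge a_d$. The constant $a_d$ is chosen in Lemma 6.

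**Proposition 5.** *Let $a$ be admissible. There are $R\ge1$ and $b>0$ such that, for all large $N$, there is a solution $h$ on $B_{4R}$ with $|h|\le e^N$ and the following property. Every continuous function $v$ with $|v-h|<b$ on $\overline B_R$ has a nodal domain contained in $B_R$ with inner radius at most $(a+o(1))\Phi_d(N)$.*

### 3.1 The network

**Lemma 6.** *Let $a$ be admissible and $\varepsilon=a\Phi_d(N)$. There is $q\in(0,1)$ and, for each large $N$, there are a closed set $\Sigma\subset\mathbb R^d$, an open set $T\supset\Sigma$ and a positive measure $\sigma$ on $\Sigma$, with these properties.*

1. *$\Sigma$ is $\varepsilon$-dense.*
2. *$\sigma\to q\,dx$ as $N\to\infty$.*
3. *For fixed $\eta>0$, uniformly in $x\in\overline T$,*
$$\int_{B(x,\eta)}G(x-y)\,d\sigma(y)\ge1-o(1).$$
4. *Fix $R\ge1$ and let $N$ be large. For each $y\in\Sigma\cap\overline B_R$ there are points $y_0,\dots,y_L=y$ in $\overline B_{5R}$ and radii $\frac18\ge r_0\ge\dots\ge r_L\ge\frac1N$ such that*
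$$|y_0|=5R,\qquad|y_{i+1}-y_i|\le r_i,\qquad B(y_i,8r_i)\subset T,\qquad\alpha^L\ge N^{-1/2}.$$

*Proof for $d=3$.* Lemma 4 gives a periodic network $\Sigma_*$ with length density $\theta_*<a^2/(2\pi)$. Let $\Sigma=\varepsilon\Sigma_*$, and let $T$ be its open $\rho$-neighbourhood, where
$$\rho=\frac{(\log\log N)^2}{\log N}.$$
Put
$$\sigma=\frac{2\pi}{\log\log N}\,\mathcal H^1|_\Sigma+8\pi\varepsilon^4\sum_v\delta_v,$$
where $v$ runs over the endpoints of the segments forming $\Sigma$.

Property 1 is clear. The atoms have mass $O(\varepsilon)$ per unit volume, so property 2 holds with $q=2\pi\theta_*/a^2$.

Let $x\in\overline T$, and take a point $x'$ on one of the segments with $|x-x'|\le\rho\le\varepsilon^4$. If $x'$ is within $\varepsilon^4$ of an endpoint, the atom there contributes at least $1$ to the integral in property 3. Otherwise the segment contributes at least
$$\frac{2\pi}{\log\log N}\cdot\frac{2}{4\pi}\int_0^{\varepsilon^4}\frac{dt}{t+\rho}=1-o(1).$$

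Finally, $y$ is joined to $\partial B_{5R}$ by a simple path in $\Sigma\cap\overline B_{5R}$, whose length is $O(\varepsilon^{-2})$. Follow it backwards with steps and radii $\rho/8$. Then $L=O(\varepsilon^{-2}/\rho)=o(\log N)$, which gives property 4.

*Proof for $d\ge4$.* Let $\ell_j=2^j\varepsilon/\sqrt d$ for $0\le j\le j_*$, where $j_*$ is maximal with $\ell_{j_*}\le1/(2d)$. Let $\Sigma_j$ be the union of the axis-parallel lines through the points of $\ell_j\mathbb Z^d$. Its length density is $d\,\ell_j^{1-d}$, and $\Sigma_{j+1}\subset\Sigma_j$. Define $m_j$ and $\rho_j$ by
$$m_j=2^{-j-2}\ell_j^{d-1}/d,\qquad(2\rho_j)^{d-3}=\gamma_dm_j,$$
and set
$$\Sigma=\Sigma_0,\qquad T=\bigcup_j\{x:\operatorname{dist}(x,\Sigma_j)<\rho_j\},\qquad\sigma=\sum_jm_j\,\mathcal H^1|_{\Sigma_j}.$$
The radii $\rho_j$ increase with $j$, and
$$\ell_j/\rho_j=C_d\,(2^j\varepsilon^2)^{-1/(d-3)},\qquad\rho_{j_*}\asymp\varepsilon^{1/(d-3)}.\tag{2}$$

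Property 1 is clear. The $j$-th term of $\sigma$ tends to $2^{-j-2}dx$, and it has mass at most $C2^{-j}$ on every unit ball. So property 2 holds with $q=\frac12$.

If $\operatorname{dist}(x,\Sigma_j)\le\rho_j$, then $B(x,2\rho_j)$ contains a segment of $\Sigma_j$ of length $2\rho_j$. This segment contributes at least $\gamma_dm_j(2\rho_j)^{3-d}=1$. This proves property 3.

For property 4, move from $y$ along $\Sigma_0$ to a point of $\ell_0\mathbb Z^d$. Then, for $j=0,\dots,j_*-1$, move along $\Sigma_j$ from $\ell_j\mathbb Z^d$ to $\ell_{j+1}\mathbb Z^d$ by a path of length at most $d\ell_j$. The total length so far is at most $1$. Then follow a line of $\Sigma_{j_*}$ to $\partial B_{5R}$. Traverse this path backwards, with radii $\rho_j/8$ and steps at most $\rho_j/8$ on the part at level $j$. By (2),
$$L\le C_d\sum_j\frac{\ell_j}{\rho_j}+\frac{CR}{\rho_{j_*}}+C(j_*+1)\le C_d'\,a^{-2/(d-3)}\log N+o(\log N).$$
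Choose $a_d$ so large that $a\ge a_d$ implies $\alpha^L\ge N^{-1/2}$ for large $N$. ∎

### 3.2 A singular model

Let $\varphi_X$ be the radial solution with $\varphi_X(0)=1$. For $0<r\le1$ put
$$\mathcal G_X(r)=\varphi_X(r)\int_r^1\frac{dt}{|S^{d-1}|\,s(t)^{d-1}\varphi_X(t)^2},$$
and continue this function as a radial solution for $r>1$. Then $\mathcal G_X(x,y)=\mathcal G_X(\operatorname{dist}_X(x,y))$ is, on bounded coordinate sets, a symmetric fundamental solution of $-(\Delta_X+1)$. Write $\varphi$ and $\mathcal G$ for the Euclidean functions.

The formula and continuous dependence for ODEs give the following facts on any fixed bounded set.

- As $N\to\infty$, $\varphi_X\to\varphi$ and $\mathcal G_X(x,y)/G(x-y)\to\mathcal G(x,y)/G(x-y)$ uniformly.
- The ratio $\mathcal G(x,y)/G(x-y)$ is bounded, and it tends to $1$ as $|x-y|\to0$.

The Bessel function $\varphi(r)$ decreases from $1$ to a first local minimum value $-m\in(-1,0)$. Let $\psi(x)=\varphi(\sqrt{1-q}\,|x|)$, and let $R\ge1$ be the radius at which $\psi$ reaches this minimum. Define
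$$F=(\psi+m)\mathbf 1_{B_R},\qquad W=\psi+qm,\qquad b=(1-q)m/3.$$
Then $F$ is continuous and nonnegative, and $W(0)>1>3b$. With the Euclidean Laplacian,
$$(\Delta+1)W=qF,\qquad W=F-3b\qquad\text{on }\overline B_R.$$
Thus $W+q\int\mathcal G(\cdot,y)F(y)\,dy$ is a regular radial Euclidean solution in $B_R$. It therefore equals $A\varphi$ for a constant $A$. Put
$$U(x)=\int\mathcal G_X(x,y)F(y)\,d\sigma(y),\qquad w=A\varphi_X-U,\qquad K=\overline B_R\setminus T.$$

**Lemma 7.** *For large $N$ we have $w\le-2b$ on $\partial K$, and $w(x_*)\ge2b$ at some point $x_*\in K$.*

*Proof.* Fix a small $\eta>0$. Take a continuous cutoff in $|x-y|$, with values in $[0,1]$, equal to $1$ on $[0,\eta]$ and to $0$ beyond $2\eta$. Use it to split $U=U_{\rm near}+U_{\rm far}$. By property 2 and equicontinuity of the truncated kernels,
$$A\varphi_X-U_{\rm far}=W+O(\eta^2)+o(1)\quad\text{uniformly on }\overline B_R.$$
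Also $U_{\rm near}\ge0$ and $\int_{B_R}U_{\rm near}\,dx=O(\eta^2)$. By property 3 and the continuity of $F$,
$$U_{\rm near}\ge F-\delta(\eta)-o(1)\quad\text{on }\overline T\cap\overline B_R,$$
where $\delta(\eta)\to0$ as $\eta\to0$.

Recall that $W=F-3b$ and that $F=0$ on $\partial B_R$. Taking $\eta$ small and then $N$ large gives $w\le-2b$ on $(\overline T\cap\overline B_R)\cup\partial B_R$. This set contains $\partial K$.

Since $W>1$ near the origin, the integral bound on $U_{\rm near}$ gives a point $x_*\in B_R$ with $w(x_*)\ge2b$. By the previous paragraph, $x_*\notin T$. ∎

### 3.3 Removing the singularities

**Lemma 8.** *For large $N$ there is a solution $h_1$ on $B_{4R}$ with $|h_1|\le e^N/2$ and $\max_K|U-h_1|<b$.*

*Proof.* By property 4, $K$ is at distance at least $1/N$ from the support of $F\sigma$. So $U$ is continuous on $K$, and $|U|\le CN^{d-2}$ there.

Let $\mathcal C\subset C(K)$ be the set of restrictions of solutions on $B_{4R}$ bounded by $e^N/2$. It is convex and symmetric. If the lemma fails, the Hahn–Banach theorem gives a signed measure $\nu$ on $K$, of total variation one, with
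$$\int U\,d\nu\ \ge\ b+\sup_{f\in\mathcal C}\Big|\int f\,d\nu\Big|.\tag{3}$$
In particular, every bounded solution $f$ on $B_{4R}$ satisfies
$$\Big|\int f\,d\nu\Big|\le CN^{d-2}e^{-N}\sup_{B_{4R}}|f|.\tag{4}$$

The function $V(y)=\int\mathcal G_X(x,y)\,d\nu(x)$ is a solution in $B_{6R}\setminus K$. Fix $y\in\Sigma\cap\overline B_R$ and take its chain from property 4. Each ball $B(y_i,4r_i)$ is at distance at least $1/N$ from $K$, so $|V|\le N^d$ on it. Put
$$\delta_i=N^{-d}\sup_{B(y_i,r_i)}|V|.$$
For $z\in B(y_0,r_0)$, the function $\mathcal G_X(\cdot,z)$ is a uniformly bounded solution on $B_{4R}$. Hence (4) gives $\delta_0\le e^{-N}$.

Since $B(y_{i+1},r_{i+1})\subset B(y_i,2r_i)$, (A) gives $\delta_{i+1}\le C_0\delta_i^\alpha$. Therefore
$$|V(y)|\le C_0^{1/(1-\alpha)}N^de^{-\alpha^LN}\le CN^de^{-\sqrt N}.$$
The mass of $F\sigma$ is bounded, so $\int U\,d\nu=\int VF\,d\sigma=O(N^de^{-\sqrt N})$. This contradicts (3) for large $N$. ∎

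*Proof of Proposition 5.* Take $h=A\varphi_X-h_1$. Then $|h|\le e^N$, and $|h-w|<b$ on $K$. If $|v-h|<b$ on $\overline B_R$, Lemma 7 gives $v(x_*)>0$ and $v<0$ on $\partial K$. The nodal domain containing $x_*$ therefore lies in the interior of $K$, and it misses the $\varepsilon$-dense set $\Sigma$. On bounded sets, geodesic and coordinate distances agree up to a factor $1+o(1)$. ∎

## 4. Eigenfunctions on spheres and tori

Expand a solution on $B_{4R}$ as $h=\sum_m\phi_m(r)Y_m(\omega)$. Here $Y_m$ is a spherical harmonic of degree $m$ on $S^{d-1}$, and $\phi_m$ is the regular solution of
$$\mathcal L_m\phi:=\phi''+(d-1)\frac{s'}{s}\phi'+\Big(1-\frac{m(m+d-2)}{s^2}\Big)\phi=0.$$
Let $\Pi_nh$ be the sum of the terms with $m\le n$.

**Lemma 9.** *For $n\ge9R^2$,*
$$\sup_{B_R}|h-\Pi_nh|\le Cn^d\,3^{-n}\sup_{B_{4R}}|h|.$$

*Proof.* Let $m>n$ and $0<r\le3R$. Since $s\le r$ and $s'/s\le1/r$,
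$$\mathcal L_mr^{m-1}\le r^{m-3}\big(r^2-(2m+d-3)\big)\le0.$$
The zeroth-order coefficient of $\mathcal L_m$ is negative, and $\phi_m(0)=0$. The maximum principle gives $|\phi_m(r)|\le(r/3R)^{m-1}|\phi_m(3R)|$. The projection onto harmonics of degree $m$ has norm at most $Cm^d$ on $C(S^{d-1})$. Summing over $m>n$ proves the lemma. ∎

Since $e<3$, the function $h$ of Proposition 5 satisfies
$$\sup_{B_R}|h-\Pi_Nh|\to0\qquad(N\to\infty).\tag{5}$$

**Spheres.** Let $\lambda=k(k+d-1)$, and let $\mathcal E_k$ be the corresponding eigenspace of $S^d$. In polar coordinates $(\vartheta,\omega)$ about a point $p$, the space $\mathcal E_k$ is an orthogonal sum of blocks indexed by $0\le m\le k$. The $m$-th block consists of the functions
$$\sin^m\vartheta\;\frac{C^{\beta}_{k-m}(\cos\vartheta)}{C^{\beta}_{k-m}(1)}\;Y(\omega),\qquad\beta=m+\frac{d-1}2.\tag{6}$$
Here $C_l^\beta$ is the Gegenbauer polynomial and $Y$ is a spherical harmonic of degree $m$.

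Let $X$ be the sphere of radius $\sqrt\lambda$, and take $N=k$. By (6), $\Pi_Nh$ is the restriction of a global eigenfunction. By (5) and Proposition 5,
$$\mathfrak r_{S^d}(\lambda)\le(a+o(1))\,\Phi_d(k).\tag{7}$$

**Tori.** Let $X=\mathbb R^d$ and $N=\lfloor\lambda^{\gamma/3}\rfloor$, with $\gamma$ from (C). For $Y$ of degree $m$,
$$\int_{S^{d-1}}e^{ir\omega\cdot\xi}\,Y(\xi)\,d\xi=(2\pi)^{d/2}\,i^m\,r^{1-d/2}J_{m+d/2-1}(r)\,Y(\omega).$$
The Bessel series gives $J_\nu(1)\ge2^{-\nu-1}/\Gamma(\nu+1)$. Comparing coefficients at $r=1$, we obtain
$$\Pi_Nh(x)=\int_{S^{d-1}}e^{ix\cdot\xi}\,p(\xi)\,d\xi,\qquad\|p\|_{L^1}\le e^{CN\log N}.$$

Let $P$ be a polynomial of degree at most $N^2$. Bernstein's inequality on great circles and (C) give $\sup_{S^{d-1}}|P|\le2\max_{\mathcal D_\lambda}|P|$. By Hahn–Banach there are complex numbers $c_\xi$ such that, for all these $P$,
$$\sum_{\xi\in\mathcal D_\lambda}c_\xi P(\xi)=\int Pp\,d\xi,\qquad\text{and}\qquad\sum|c_\xi|\le2\|p\|_{L^1}.$$
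Apply this to the Taylor polynomial of $e^{ix\cdot\xi}$ in $\xi$. The function $v(x)=\operatorname{Re}\sum c_\xi e^{ix\cdot\xi}$ then satisfies
$$\sup_{B_R}|v-\Pi_Nh|\le3\|p\|_{L^1}\frac{R^{N^2+1}}{(N^2+1)!}\to0.$$
Since $v(\sqrt\lambda\,\cdot)$ is an eigenfunction of $\mathbb T^d$, (5) and Proposition 5 give
$$\mathfrak r_{\mathbb T^d}(\lambda)\le(a+o(1))\,\Phi_d(\lambda^{\gamma/3}).\tag{8}$$

For fixed $c>0$ we have $\Phi_d(\lambda^c)\asymp\Phi_d(\lambda)$ and $\Phi_3(\lambda^c)\sim\Phi_3(\lambda)$. Thus (7) and (8) prove the upper bound in Theorem 1. Letting $a\downarrow\kappa$ proves the upper bounds in Theorem 2.

## 5. The lower bound

**Proposition 10.** *There are constants $\kappa_d>0$, with $\kappa_3=\kappa$, for which the following holds. Let $u_n$ be eigenfunctions on a closed $d$-manifold $M$ with $\lambda_n\to\infty$, and let $\Omega_n$ be nodal domains of $u_n$. Suppose that $N_n\to\infty$ and*
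$$\sup_M|u_n|\le e^{N_n}\sup_{\Omega_n}|u_n|.$$
*Then*
$$\liminf_{n\to\infty}\frac{\sqrt{\lambda_n}\,\operatorname{inrad}\Omega_n}{\Phi_d(N_n)}\ge\kappa_d.$$

By (B) we may always take $N_n=\lambda_n$. So this proposition completes the proofs of Theorems 1 and 2.

*Proof.* We usually omit the index $n$. Suppose that along a subsequence
$$\sqrt\lambda\operatorname{inrad}\Omega\le\varepsilon:=a\Phi_d(N)$$
for a fixed $a>0$. We must show that $a\ge\kappa_d$.

**Step 1: blow-up.** Normalize $u$ so that $u>0$ on $\Omega$ and $\max_\Omega u=1$. Multiply the metric by $\lambda\varepsilon^{-2}$, and use normal coordinates centred at a maximum point of $u$ in $\Omega$. The new metrics converge locally smoothly to the Euclidean one. We have
$$\Delta u+\varepsilon^2u=0,\qquad u(0)=1,\qquad|u|\le e^N,$$
and $M\setminus\Omega$ is $1$-dense. Consider the Lipschitz function
$$f=\varepsilon^{-2}(1-u\mathbf 1_\Omega)\ge0.$$
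It vanishes at the origin and equals $\varepsilon^{-2}$ outside $\Omega$. Kato's inequality $\Delta(u\mathbf 1_\Omega)\ge-\varepsilon^2u\mathbf 1_\Omega$ gives $\Delta f\le1$. So
$$\mu_n=(1-\Delta f)\,d\mathrm{vol}$$
is a positive measure.

By the weak Harnack inequality [GT, Theorem 8.18], $f$ is bounded in $L^1$ on each fixed ball. Hence the measures $\mu_n$ are locally uniformly bounded. Pass to a subsequence along which:

- $f\,d\mathrm{vol}$ converges to a measure $f_\infty\ge0$;
- $\mu_n$ converges to a measure $\mu$;
- $M\setminus\Omega$ converges in the Kuratowski sense to a closed set $\Sigma\subset\mathbb R^d$.

Then $\Sigma$ is $1$-dense and $\Delta f_\infty=1-\mu$. It follows that
$$\liminf_{S\to\infty}\frac{\mu(B_S)}{|B_S|}\le1.\tag{9}$$
Indeed, otherwise a mollification $\tilde f\ge0$ of $f_\infty$ would satisfy $\int_{B_S}\Delta\tilde f\le-cS^d$ for all large $S$. Its spherical means would then tend to $-\infty$.

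**Step 2: a potential estimate.** Fix $\eta\in(0,1)$ and a bounded set. For large $n$ and all $x$ in that set, we claim that
$$f(x)\le(1+\eta)\int_{B(x,\eta)}G(x-y)\,d\mu_n(y)+C,\tag{10}$$
with $C$ independent of $n$ and $x$.

Let $r$ be the geodesic distance from $x$, and put
$$\Psi=\gamma_d\,(r^{2-d}+r^{5/2-d})\,\chi(r).$$
Here $0\le\chi\le1$ is smooth, equals $1$ near $0$, and is supported in $r<\eta^2/4$. For large $n$ we have $0\le\Psi\le(1+\eta)G(x-\cdot)\mathbf 1_{B(x,\eta)}$. Since $\Delta r=(d-1)/r+O(r)$, for $r>0$ we have
$$\Delta(r^{2-d}+r^{5/2-d})=-\tfrac12\big(d-\tfrac52\big)r^{1/2-d}+O(r^{2-d}),$$
and this is bounded above. Hence $\Delta\Psi\le-\delta_x+C_\eta$.

We may integrate by parts, because $f$ is Lipschitz and $\nabla\Psi\in L^1$ (truncate $\Psi$ and pass to the limit). This gives
$$-\int\Psi\,d\mu_n\le\int f\,\Delta\Psi\le-f(x)+C_\eta\|f\|_{L^1(B(x,1))},$$
which proves (10).

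**Step 3: chains outside $\Omega$.** On $|x|\le1/(2\varepsilon)$ put
$$\phi=1-\varepsilon^2|x|^2,\qquad H=|u|/\phi.$$
Then $|u|\le H\le\frac43|u|$. For large $n$ we have $\Delta\phi+\varepsilon^2\phi<0$, so $H$ has no positive local maximum. Fix $H_0\ge2$ with $H_0^{\alpha/2}\ge\frac43C_0$. Points where $H\ge H_0$ lie outside $\Omega$.

Every $z\in\Sigma$ is a limit of points $z_n$ with $H(z_n)\ge H_0$. Otherwise, along a subsequence, $|u|\le H_0$ on a fixed ball about $z$. By the gradient estimate, $u\mathbf 1_\Omega$ is then uniformly Lipschitz near $z$, and it vanishes at points tending to $z$. So $f\ge\varepsilon^{-2}/2$ on a fixed ball, contradicting the $L^1$ bound.

Fix $z\in\Sigma$ and $t>0$. Let $\rho=\rho_n\to0$ be radii, to be chosen below. Put $x_0=z_n$, and let $x_{j+1}$ maximize $H$ on $\overline B(x_j,2\rho)$. The values $H(x_j)$ strictly increase. Hence $|x_j-x_i|>2\rho$ whenever $j\ge i+2$, so the chain leaves $B(z,t)$. Stop it at its first exit.

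Call $x_j$ *exceptional* if $\Omega$ fills at least half of $B(x_j,\rho)$. At an exceptional point other than the last, apply (A) with $E=\Omega\cap B(x_j,\rho)$. Since $|u|\le1$ on $E$,
$$H(x_j)\le\tfrac43C_0\,H(x_{j+1})^{1-\alpha}\le H(x_{j+1})^{1-\alpha/2}.$$
Along the chain, $\log2\le\log H\le N+1$. So there are at most $C_1\log N$ exceptional points, where $C_1$ depends only on $d$.

Along a further subsequence, the chains converge in the Hausdorff metric to a continuum $P=P(z,t)$ with
$$z\in P\subset\Sigma\cap\overline B(z,t),\qquad\operatorname{diam}P\ge t.$$
This subsequence may depend on $z$ and $t$, but $\mu$ and $\Sigma$ do not.

**Step 4: the mass of a chain.** Let $D$ be the diameter of the chain. Project the chain orthogonally to a line on which its image has diameter $D$. Between the extreme projections, mark $\lfloor D/2\rho\rfloor$ consecutive half-open intervals of length $2\rho$. Each contains the projection of a chain point. Select one such point for each interval, and discard the exceptional ones.

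For each remaining point $x_j$, spread mass $2\rho$ uniformly over $B(x_j,\rho)\setminus\Omega$. The resulting measure $\nu$ has total mass
$$D-2\rho\,(C_1\log N+1)\le|\nu|\le D.\tag{11}$$

Each piece of $\nu$ has Newtonian potential at most $C_d\rho^{3-d}$. If the interval of a piece is $i\ge3$ places away from the projection of a point $y$, then the piece is at distance at least $2\rho(i-2)$ from $y$. Therefore
$$\sup G*\nu\le C_d\,\rho^{3-d}+2\gamma_d(2\rho)^{3-d}\sum_{1\le i\le D/2\rho}i^{2-d}\le
\begin{cases}\frac1{2\pi}\log\frac1\rho+O(1),&d=3,\\[2pt]C_d'\,\rho^{3-d},&d\ge4.\end{cases}\tag{12}$$

Let $P^{2\eta}$ be the closed $2\eta$-neighbourhood of $P$. Integrate (10) against $\nu$. Since $f=\varepsilon^{-2}$ outside $\Omega$, we obtain
$$|\nu|\le(1+\eta)\,\varepsilon^2\,(\sup G*\nu)\,\mu_n(P^{2\eta})+o(1).\tag{13}$$

**Step 5: the case $d\ge4$.** Take $t=1$ and $\rho=1/(8C_1\log N)$. Then $|\nu|\ge\frac12$ for large $n$, and $\varepsilon^2\rho^{3-d}=C_da^2$. Let $n\to\infty$ and then $\eta\to0$ in (13). This gives $\mu(P)\ge c_da^{-2}$.

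Since $\Sigma$ is $1$-dense, every closed ball of radius $2$ has $\mu$-measure at least $c_da^{-2}$. By (9), $a$ is bounded below by a constant $\kappa_d>0$.

**Step 6: the case $d=3$.** Take $\rho=1/(\log N\cdot\log\log N)$. By (11), $|\nu|\to\operatorname{diam}P$. Also $\varepsilon^2\log(1/\rho)\to a^2$. Letting $n\to\infty$ and then $\eta\to0$ in (12) and (13) gives
$$\operatorname{diam}P(z,t)\le\frac{a^2}{2\pi}\,\mu\big(P(z,t)\big)\qquad(z\in\Sigma,\ t>0).\tag{14}$$

Let $Q$ be an open cube of large side $s$, and let $\delta>0$. Apply (D) to $\Sigma\cap Q$ and the family of continua $P(z,t)\subset Q$ of diameter at most $\delta$. By (14), any disjoint subfamily satisfies
$$\sum\operatorname{diam}P_i\le\frac{a^2}{2\pi}\mu(Q)<\infty.$$
So one such subfamily covers $\Sigma\cap Q$ up to a set of length zero. Letting $\delta\to0$, we get
$$\ell:=\mathcal H^1(\Sigma\cap Q)\le\frac{a^2}{2\pi}\,\mu(Q).\tag{15}$$

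It remains to bound $\ell$ from below. Put $t=\sqrt s$. Let $Q'\subset Q''$ be the closed cubes concentric with $Q$ of sides $s-2t-4$ and $s-2$. Consider the components of $\Sigma\cap Q''$ that come within distance $1$ of $Q'$. Each contains a continuum $P(z,t)$, so each has length at least $t$. Hence there are at most $\ell/t$ of them.

Their closed $1$-neighbourhoods all meet the connected set $Q'$, and together they cover it. So these components can be joined into one continuum by at most $\ell/t$ segments of length at most $2$. Thus
$$\Lambda(s-2t-4)\le\ell\,(1+2/t).$$
It follows that $\ell\ge(\theta-o(1))s^3$ as $s\to\infty$, uniformly in the position of $Q$.

Fill large balls with disjoint cubes of side $s$, use (15) and (9), and let $s\to\infty$. The result is $\theta\le a^2/(2\pi)$, that is, $a\ge\kappa$. ∎

## 6. Random spherical harmonics

Give $\mathcal E_k$ the Hilbert norm
$$\|f\|^2=\frac{\dim\mathcal E_k}{\operatorname{vol}S^d}\int_{S^d}f^2.$$
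Its reproducing kernel $Z$ satisfies $Z(x,x)=1$, so $\sup|f|\le\|f\|$. By [Sz, Theorem 7.32.2],
$$|Z(x,y)|\le C\,(k\operatorname{dist}(x,y))^{-(d-1)/2}\qquad\text{if }\operatorname{dist}(x,y)\le\pi/2.\tag{16}$$

Since $\mathfrak r$ is unchanged by scalar multiples, we may take $u$ to be a standard Gaussian vector in $\mathcal E_k$. Each value $u(x)$ is then a standard normal variable. By Bernstein's inequality, $\sup|u|$ is at most twice the maximum of $|u|$ on a suitable net of $O(k^d)$ points. Hence, with probability tending to one,
$$\sup|u|\le\log k.\tag{17}$$

### The lower bound in Theorem 3

The expected volume of $\{|u|\le k^{-d-1}\}$ is $O(k^{-d-1})$. Every nodal domain has volume at least $ck^{-d}$. By Markov's inequality, with probability tending to one, $\sup_\Omega|u|\ge k^{-d-1}$ for all nodal domains $\Omega$.

Together with (17), this allows us to apply Proposition 10 with $N=(d+2)\log k$. We obtain $\mathfrak r(u)\ge(\kappa_d-o(1))\Phi_d(\log\lambda)$.

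### The upper bound in Theorem 3

Let $\mathcal E_{p,n}\subset\mathcal E_k$ be the sum of the blocks (6) about $p$ with $m\le n$. Let $S_p$ be the geodesic sphere of radius $1/(2k)$ about $p$, with its normalized measure.

**Lemma 11.** *Let $1\le n\le k/2$, $f\in\mathcal E_{p,n}$ and $f'\in\mathcal E_{p',n}$. Then*
$$\|f\|\le e^{Cn^2}\|f\|_{L^2(S_p)},\qquad|\langle f,f'\rangle|\le e^{Cn^2}\|f\|\,\|f'\|\sup_{S_p\times S_{p'}}|Z|.$$

*Proof.* The restriction map $\mathcal R:\mathcal E_k\to L^2(S_p)$ sends the blocks to mutually orthogonal subspaces, and it is a multiple of an isometry on each block. So it suffices to prove the first inequality for $f$ of the form (6), with $\|Y\|_{L^2}=1$ for the normalized measure.

The Gegenbauer quotient in (6) is a trigonometric polynomial of degree at most $k$. It is bounded by $1$ and equals $1$ at $\vartheta=0$. By Bernstein's inequality it is at least $\frac12$ on $S_p$. Thus $\|f\|_{L^2(S_p)}\ge\frac12(4k)^{-m}$.

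With $l=k-m\ge k/2$, the Gegenbauer norm formula [Sz, §4.7] gives
$$\int_0^\pi\Big(\frac{C_l^\beta(\cos\vartheta)}{C_l^\beta(1)}\Big)^2\sin^{2\beta}\vartheta\,d\vartheta=\frac{\pi\,2^{1-2\beta}\,\Gamma(2\beta)^2\,l!}{(l+\beta)\,\Gamma(\beta)^2\,\Gamma(l+2\beta)}\le e^{Cn^2}k^{-2\beta}.$$
Since $\dim\mathcal E_k\le Ck^{d-1}$, we get $\|f\|\le e^{Cn^2}k^{-m}$. This proves the first inequality.

It follows, block by block, that every $f\in\mathcal E_{p,n}$ can be written as
$$f=\mathcal R^*g=\int_{S_p}Z(\cdot,y)g(y)\,dy,\qquad\|g\|_{L^2(S_p)}\le e^{Cn^2}\|f\|.$$
Write $f'$ in the same way. Then $\langle f,f'\rangle=\iint Z(y,y')g(y)g'(y')\,dy\,dy'$, which gives the second inequality. ∎

Fix an admissible $a$, and set
$$n=\lfloor(\log k)^{1/(2d)}\rfloor,\qquad N=\lfloor n^{1/3}\rfloor,\qquad t=e^{-n/2},\qquad I=\lfloor k^{1/10}\rfloor.$$
Choose points $p_1,\dots,p_I$ spaced $1/I$ apart on a geodesic arc of length $1$. Let $P_i$ be the orthogonal projection onto $\mathcal E_{p_i,n}$. This space has dimension $D\le Cn^{d-1}$.

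*Near independence.* Take orthonormal coordinates in each $\mathcal E_{p_i,n}$, and write the covariance matrix of $(P_1u,\dots,P_Iu)$ as $\mathrm{Id}+B$. By Lemma 11 and (16),
$$\|B\|_{\rm HS}\le ID\cdot e^{Cn^2}\cdot CI/k\to0.$$
The relative entropy with respect to the standard Gaussian is $\frac12(\operatorname{tr}B-\log\det(\mathrm{Id}+B))$, which tends to zero. By Pinsker's inequality, the joint law of the $P_iu$ is within $o(1)$ in total variation of the law of independent standard Gaussians.

*One of the projections is close to the model.* Let $h_i$ be the function of Proposition 5 on the sphere of radius $\sqrt\lambda$, centred at $p_i$. Put $v_i=\Pi_Nh_i\in\mathcal E_{p_i,N}$. After dilation, $S_{p_i}$ lies in $B_R$. So (5) and Lemma 11 give $\|v_i\|\le e^{CN^2}$, and therefore $\|tv_i\|\le1$ for large $k$.

Consider the event
$$\|P_iu-tv_i\|\le tb/4.\tag{18}$$
Its probability is at least $(ct/\sqrt D)^D\ge e^{-Cn^d}\ge e^{-C\sqrt{\log k}}$. Since $Ie^{-C\sqrt{\log k}}\to\infty$, near independence shows that (18) holds for some $i$ with probability tending to one.

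*Conclusion.* Suppose that (17) holds and that (18) holds for the index $i$. In the dilated coordinates about $p_i$ we have $P_iu=\Pi_nu$. Lemma 9 gives
$$\sup_{B_R}|u-P_iu|\le Cn^d\,3^{-n}\log k=o(t).$$
Together with (18) and (5), this yields $|u/t-h_i|<b$ on $\overline B_R$. By Proposition 5,
$$\mathfrak r(u)\le(a+o(1))\,\Phi_d(N).$$
Finally, $\log N\sim\frac1{6d}\log\log k$. Hence $\Phi_d(N)\asymp\Phi_d(\log\lambda)$ and $\Phi_3(N)\sim\Phi_3(\log\lambda)$. Since every $a>\kappa$ is admissible when $d=3$, Theorem 3 follows. ∎
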